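\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{times}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}
\newtheorem{Coro}[Theo]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\G{{\mathcal G}^a}
\def\D{{\mathcal D}}
\def\I{{\mathcal I}}
\def\cS{{\mathcal S}}
\def\cA{{\mathcal A}}
\def\KK{{\boldsymbol{K}}}
\def\LL{{\boldsymbol{L}}}
\def\FF{{\boldsymbol{F}}}
\def\bk{{\boldsymbol{k}}}
\def\bl{{\boldsymbol{l}}}
\def\A{{\mathbb A}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\mo{{\mathfrak o}}
\def\mm{{\mathfrak m}}
\def\perf{{\rm perf}}
\def\supp{{\rm supp}}
\def\Hom{{\rm Hom}}
\def\Ker{{\rm Ker}}
\def\Coker{{\rm Coker}}
\def\Pic{{\rm Pic}}
\def\dv{{\rm div}}
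\def\ra{\rightarrow}
\newcommand{\step}[1]{\medskip\noindent{\em Step #1.}}

\title[Function fields]{Reconstruction of function fields over arbitrary ground fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a function field of dimension $\ge 2$ over any field of characteristic $\neq\ell$ is determined, up to purely inseparable extensions, by the commuting pairs in its group of characters modulo $\ell$, together with the restriction of characters to the ground field. Over finite, local, real closed and algebraically closed fields, the commuting pairs alone suffice.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $\ell$ be a prime and $k$ a field of characteristic $\neq \ell$. A {\em function field} over $k$ is a finitely generated extension $K$ in which $k$ is algebraically closed; its dimension is its transcendence degree. Put
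$$
\G_K=\Hom(K^*/\{\pm1\},\Z/\ell).
$$
Two elements $\gamma,\delta\in\G_K$ form a {\em commuting pair} if
$$
\gamma(f)\,\delta(1-f)=\gamma(1-f)\,\delta(f)\quad\text{ for all } f\in K\setminus\{0,1\}.
$$
When $k$ contains the $2\ell$-th roots of unity, $\G_K$ is the Galois group of the maximal abelian extension of exponent $\ell$, and commuting pairs are read off from its canonical central extension.

We say that $k$ has {\em generic rank zero} if there is a finite set $T_k\subset k^*$ such that every valuation of $k$ for which $T_k$ consists of units has $\ell$-divisible value group. This holds whenever $k^*/(k^*)^\ell$ is finite: for example, for all subfields of $\bar{\F}_p$ and for local, real closed and algebraically closed fields. We prove

\begin{Theo}
\label{thm:main}
Let $K$ and $L$ be function fields of dimension at least two over fields $k$ and $l$ of characteristic $\neq\ell$. Let
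$$
\Psi\,:\,\G_K\stackrel{\sim}{\longrightarrow}\G_L
$$
be an isomorphism of profinite groups which is bijective on commuting pairs. Assume one of the following:
\begin{itemize}
\item[(A)] $\Psi$ covers an isomorphism $\G_k\ra\G_l$;
\item[(B)] $k$ and $l$ have generic rank zero.
\end{itemize}
Then, for some $\epsilon\in(\Z/\ell)^*$, the map $\epsilon^{-1}\Psi$ is induced by an isomorphism of perfect closures
$$
\iota\,:\,L^{\perf}\stackrel{\sim}{\longrightarrow}K^{\perf},\qquad \iota(l^{\perf})=k^{\perf}.
$$
The isomorphism $\iota$ is unique, up to powers of Frobenius in positive characteristic.
\end{Theo}

\begin{Coro}
\label{coro:adic}
Assume that $k$ and $l$ contain all roots of unity of $\ell$-power order. Let $\Psi$ be an isomorphism $\Hom(K^*,\Z_\ell)\ra\Hom(L^*,\Z_\ell)$ of pro-$\ell$-groups which is bijective on commuting pairs and satisfies {\rm (A)} modulo $\ell$, or {\rm (B)}. Then the conclusion of Theorem~\ref{thm:main} holds with $\epsilon\in\Z_\ell^*$.
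\end{Coro}

\begin{Coro}
\label{coro:witt}
Let $K,L$ be function fields of dimension at least two over fields of generic rank zero and characteristic $\neq\ell$, for instance over finite fields. If their Milnor {\rm K}-rings modulo $\ell$ are isomorphic in degrees $\le2$, or if $\ell=2$ and their Witt rings are isomorphic, then $K^{\perf}\simeq L^{\perf}$.
\end{Coro}

The problem goes back to Bogomolov \cite{B}. For algebraic closures of finite fields, Corollary~\ref{coro:adic} is the theorem of Bogomolov and Tschinkel \cite{BT2}, \cite{BT3}; see also Pop \cite{P2}. Topaz \cite{T2} worked modulo $\ell$ in dimension $\ge5$, given the rational subfields as additional data. The recent preprints \cite{O1} and \cite{O2} treat all algebraically closed ground fields, with coefficients $\Z_\ell$ and $\Z/\ell$, respectively. Theorem~\ref{thm:main} removes the assumption that the ground fields are algebraically closed. Over finite fields, Cadoret and Pirutka \cite{CP} recover $K$ from its integral Milnor K-ring; for earlier work on Witt rings of function fields see \cite{GM}.

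The bound on the dimension is optimal, since function fields of curves over algebraically closed fields have free Galois groups. Condition (A) is necessary for the conclusion. In general it is not automatic: the field $\mathbb C(x_1,\ldots,x_4)$ is a function field of dimension two over many different subfields. We do not know whether $\Psi$ comes from an isomorphism of fields when both (A) and (B) fail.

As in \cite{BT3}, the main task is to match one-dimensional subfields. From \cite{O2} we take the use of residual curves in positive characteristic, the Hurwitz bound for five fibers (which has a precursor in \cite{BT3}), the passage from bounded families of divisors to pencils, and the recovery of field operations from values of functions. Two new difficulties arise. First, $\Psi$ might send a valuation to one whose residue field is not finitely generated; we exclude this in Section~\ref{sect:spec}. Second, $\Psi$ does not see the degrees of closed points, which the Hurwitz bound requires. If $k$ is not algebraic over a finite field, we specialize the unknown curve so that the relevant points become rational. Over finite fields there is nothing to specialize, and we use class numbers of exceptional curves instead (Section~\ref{sect:1-dim}).

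\section{Basic algebra and geometry of fields}
\label{sect:basic}

Purely inseparable extensions change neither the group
$$
\hat K^*:=K^*/\pm(K^*)^\ell
$$
nor the commuting pairs. We therefore assume that $k$ and $l$ are perfect. A field is {\em locally finite} if it is algebraic over a finite field. ``Almost all'' means all but finitely many.

Let $X\subset\P^N$ be a normal projective model of $K$. A class $h\in\hat K^*$ is {\em ramified} along a prime divisor $A$ if its order there is prime to $\ell$; otherwise it has a restriction $h|_A$. The union of the divisors of $X$ along which $h$ ramifies is $\supp_X(h)$. A {\em pencil} is a one-dimensional subfield $E\supset k$ which is algebraically closed in $K$, and $C_E$ is its smooth projective curve. A divisor is {\em $E$-vertical} if its valuation is nontrivial on $E$.

\begin{lemm}
\label{lemm:finite}
Let $E$ be a pencil, or $E=k$. A class which becomes trivial in $K\bar E$ lies in $\hat E^*$. The classes whose support is $E$-vertical, outside a fixed finite set of divisors, form a group which is finite modulo $\hat E^*$. Distinct pencils share only finitely many vertical divisors on $X$.
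\end{lemm}

\begin{proof}
Use the inflation-restriction sequence and the finiteness of $H^1(U_{\bar E},\mu_\ell)$ for a smooth model $U$ of $K/E$. A dominant map to a surface contracts only finitely many divisors to points.
\end{proof}

\begin{lemm}
\label{lemm:split}
Let $\kappa$ be any field and $\kappa(x)\subset E\subset M$ finite separable extensions.
\begin{enumerate}
\item Infinitely many places of $E/\kappa$ split completely in $M$.
\item If $\kappa$ is Hilbertian, infinitely many places of $M/\kappa$ have local degree one over $E$ and are inert in each of finitely many given finite separable extensions of $M$.
\end{enumerate}
\end{lemm}

\begin{proof}
Write $M=E(z)$ with $M/\kappa(z)$ finite and separable. Almost all places at which $z$ takes a value in $\kappa$ have local degree one over $E$. This gives (2) and, applied to a Galois closure, (1) for infinite $\kappa$. For finite $\kappa$ use Chebotarev's theorem.
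\end{proof}

Part (2) applies to $K$ of dimension $n\ge2$, with $\kappa=k(x_1,\ldots,x_{n-1})$ (see \cite{FJ}). In particular, finitely many nontrivial classes in $\hat K^*$ stay nontrivial, simultaneously, on infinitely many divisors of $X$.

\begin{lemm}
\label{lemm:hurwitz}
Let $f$ be a nonconstant function on a smooth projective curve of genus $\mathsf g$ over an algebraically closed field of characteristic $\neq\ell$. Let $a_1,\ldots,a_5$ be distinct constants and $r$ the number of zeros of $\prod(f-a_i)$ of order prime to $\ell$. Then the separable degree $N$ of $f$ is at most $4\mathsf g+2r$.
\end{lemm}

\begin{proof}
We may assume $f$ separable. The five fibers contain at most $r+5N/2$ points, so that $2\mathsf g-2\ge-2N+5N-(r+5N/2)$.
\end{proof}

\begin{lemm}
\label{lemm:family}
Let $W\subset\hat K^*$ be a subgroup and $\cS$ an infinite set of prime divisors of bounded degree on $X_{\bar k}$. Assume that each $h\in W$ restricts to an unramified class on the normalization of almost all $A\in\cS$. Then almost all divisors of $X$ along which elements of $W$ ramify are vertical for one pencil $E$. Thus $W$ is finite modulo $\hat E^*$.
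\end{lemm}

\begin{proof}
We may assume that the set $\cS'$ of these divisors is infinite. The pencil is then unique, so that by Galois descent we may take $k=\bar k$. Let $p$ be the characteristic exponent.

There is a family $\cA\subset X\times B$ of prime divisors over an affine variety $B$ of positive dimension, whose fibers over a dense set of points are distinct members of $\cS$. After replacing $B$ by an open subset of a finite cover, the fibers of the normalization $\tilde\cA$ are the normalized fibers of $\cA$. A divisor of $\tilde\cA$ dominating $B$ meets the general fiber with multiplicity a power of $p$. Hence no $h\in W$ ramifies along such a divisor.

The map $\tilde\cA\ra X$ is dominant. For almost all $A'\in\cS'$, the divisors of $\tilde\cA$ which dominate $A'$ occur in its pullback with multiplicity a power of $p$. So they do not dominate $B$.

Choose a finite surjection $B\ra\A^s$. Let $\Phi\in K[b_1,\ldots,b_s]$ be the equation of the image of $\cA$ in $X\times\A^s$, with one coefficient equal to $1$. Some coefficient $c$ is nonconstant, since $\cA$ dominates $B$. By the above, for almost all $A'\in\cS'$ the components of $\{\Phi|_{A'}=0\}\subset\A^s_{k(A')}$ are defined over $k$. Thus $c$ is constant on $A'$, and we take the pencil containing $c$.
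\end{proof}

\begin{lemm}
\label{lemm:frob}
Let $g_1,\ldots,g_r$ be functions on an irreducible variety $Z$ of dimension $d\ge1$ over $\bar\F_q$, and let $H\subset\A^r$ be closed and defined over $\F_q$. Assume that for all $z$ in a dense open subset of $Z(\bar\F_q)$ there is a point of $H$ whose $i$-th coordinate is conjugate to $g_i(z)$ over $\F_q$, for each $i$. Then $(g_1^{q^{e_1}},\ldots,g_r^{q^{e_r}})$ maps $Z$ to $H$, for some $e_i\ge0$.
\end{lemm}

\begin{proof}
Let $N$ be large and such that everything is defined over $\F_{q^N}$. A point $z\in Z(\F_{q^N})$ in the open subset gives exponents $e_i\in\Z/N$ with $(g_i(z)^{q^{e_i}})\in H$. A common shift puts them in the interval $[0,N-N/r]$. If the claim fails, each of the at most $N^r$ tuples confines $z$ to a hypersurface of degree $O(q^{N-N/r})$. This accounts for $O(N^rq^{Nd-N/r})$ points, contradicting the Lang--Weil estimate.
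\end{proof}

\begin{lemm}
\label{lemm:factor}
Let $A\ra C_1$ and $A\ra C_2$ be finite maps of smooth projective integral curves over $k$. If closed points with the same image in $C_1$ have the same image in $C_2$, then $k(C_2)\subset k(C_1)^{\perf}$.
\end{lemm}

\begin{proof}
Let $z\in k(C_2)$ be nonconstant and $\sigma$ an automorphism of a normal closure of $k(A)/k(C_1)$. At each point, the values of $z$ and $\sigma z$ are conjugate over $k$. If $k$ is infinite, the values in $k$ show that $\sigma z=z$. If $k=\F_q$, Lemma~\ref{lemm:frob} gives $\sigma z=z^{q^e}$ with $e\in\Z$, and $e=0$ since $z$ and $\sigma z$ have the same degree.
\end{proof}

A statement holds for {\em generic} valuations of $k$ if it holds whenever a suitable finite subset of $k^*$ consists of units. A normal projective variety $X$, with finitely many functions and divisors, is defined over a finitely generated subring of $k$. By \cite[\S 9]{EGA} it has {\em good reduction} $X_\rho$ at a generic valuation $\rho$, in the following sense:
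\begin{itemize}
\item $X_\rho$ is normal, and its components define extensions of $\rho$ to $k(X)$ with the same value group, the {\em Gauss extensions}, for which the given functions are units;
\item reduction preserves the geometric components of $X$ and of the given divisors, their degrees and multiplicities, the genera of smooth curves, and the property of a given function not to be an $\ell$-th power on a geometric component.
\end{itemize}
By dominating closed points of the subring we find generic valuations with locally finite residue field. If $k$ is not locally finite, there are infinitely many of these, and by Chebotarev's theorem \cite{S} we may require them to split completely in a given finite extension of $k$.

\section{Galois groups}
\label{sect:gal}

We define $\G_F$, $\hat F^*$ and commuting pairs as above for every field $F$, including residue fields of characteristic $\ell$. The words ``commute'', ``center'' and ``centralizer'' always refer to commuting pairs. The compact group $\G_F$ is dual to $\hat F^*$, and $\Psi$ is dual to an isomorphism
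$$
\Psi^*\,:\,\hat L^*\ra\hat K^*.
$$
Condition (A) says that $\Psi^*(\hat l^*)=\hat k^*$.

If $K$ contains all roots of unity of $\ell$-power order, Kummer theory identifies $\Hom(K^*,\Z_\ell)$ with its abelianized pro-$\ell$ Galois group. By the Merkurjev--Suslin theorem, a pair commutes in our sense if and only if its lifts to the abelian-by-central quotient commute (see \cite{BT1}, \cite{T1}). Thus the bijection of fans assumed in \cite{BT3} is a bijection on commuting pairs.

\begin{lemm}
\label{lemm:milnor}
Let $K,L$ be function fields of dimension $\ge2$ and $\phi:L^*/\ell\ra K^*/\ell$ an isomorphism preserving the vanishing of symbols in ${\rm K}_2/\ell$, in both directions. Then $\phi$ induces an isomorphism $\G_K\ra\G_L$ which is bijective on commuting pairs.
\end{lemm}

\begin{proof}
Let $\ell=2$ and $c=-\phi(-1)$. The relation $\{f,-f\}=0$ gives $\{g,c\}=0$ for all $g\in K^*$. Taking residues, we see from Lemma~\ref{lemm:split} that $c$ is a square. So $\phi(-1)=-1$, for every $\ell$. A pair $\gamma,\delta$ commutes if and only if $\gamma(f)\delta(g)=\gamma(g)\delta(f)$ whenever $\{f,g\}=0$.
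\end{proof}

\section{Valuations}
\label{sect:val}

We refer to \cite{EP} for general facts. A valuation $\nu$ of a field $F$ has ring $\mo_\nu$, maximal ideal $\mm_\nu$, value group $\Gamma_\nu$ and residue field $\FF_\nu$. Its {\em inertia} and {\em decomposition} groups $\I_\nu\subset\D_\nu\subset\G_F$ are the annihilators of $\mo_\nu^*$ and of $1+\mm_\nu$. We have
$$
\I_\nu=\Hom(\Gamma_\nu,\Z/\ell),\qquad \D_\nu/\I_\nu=\G_{\FF_\nu},
$$
and two elements of $\D_\nu$ commute if and only if their images do. If $\mu$ refines $\nu$ then $\I_\nu\subset\I_\mu\subset\D_\mu\subset\D_\nu$. If $\nu$ and $\mu$ are incomparable, with finest common coarsening $\lambda$, the approximation theorem gives
\begin{equation}
\label{eqn:incomp}
\D_\nu\cap\D_\mu=\I_\lambda.
\end{equation}
An element is {\em valuative} if it lies in some inertia group. By \eqref{eqn:incomp}, an element of $\D_\nu$ is valuative if and only if its image in $\G_{\FF_\nu}$ is.

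\begin{thm}[{\cite[\S3]{T1}; see also \cite{BT1}}]
\label{thm:pairs}
Let $F$ be any field and $\gamma,\delta\in\G_F$ a commuting pair. Then there is a valuation $\nu$ such that $\gamma,\delta\in\D_\nu$ and $\langle\gamma,\delta\rangle$ has cyclic image in $\D_\nu/\I_\nu$. The same holds with coefficients $\Z_\ell$.
\end{thm}

The following consequences are standard (cf.\ \cite{T1}).

\begin{lemm}
\label{lemm:local}
\
\begin{enumerate}
\item Let $I$ be a set of pairwise commuting valuative elements. There is a coarsest valuation $\nu_I$ with $I\subset\I_{\nu_I}$. Its maximal ideal is the union of the chain of ideals $\mm_{\nu_\gamma}$, $\gamma\in I$, and $\D_{\nu_I}$ is the centralizer of $I$.
\item An element commuting with two noncommuting elements is valuative.
\item The valuative elements form a closed set. On this set, $\nu_\gamma(f)>0$ is an open condition on $\gamma$, for each $f\in F^*$.
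\end{enumerate}
Parts {\rm (1)} and {\rm (2)} also hold with coefficients $\Z_\ell$.
\end{lemm}

\begin{proof}
For $\gamma\in\I_\nu$, let $\nu_\gamma$ be the coarsening of $\nu$ by the largest convex subgroup killed by $\gamma$. By \eqref{eqn:incomp} it depends only on $\gamma$. Put
$$
H_\gamma=\{h\in\mm_{\nu_\gamma}\,|\,\gamma(h)\neq0\}=\{h\,|\,\gamma(h)\neq0,\ \gamma(1-h)=0\}.
$$
For any other nonzero $f\in\mm_{\nu_\gamma}$ there is an $h\in H_\gamma$ of smaller value, and
$$
f=(f+h)-h,\qquad 1-f=(1-h')/(1-h),\qquad\text{with } f+h,\,h'\in H_\gamma.
$$
The first formula gives the openness in (3). The closedness holds because an ultrafilter limit of valuation rings is a valuation ring. If $\delta$ commutes with $\gamma$, then $\delta(1-h)=0$ for $h\in H_\gamma$, so $\delta\in\D_{\nu_\gamma}$ by the second formula. If $\delta$ is also valuative, \eqref{eqn:incomp} shows that $\nu_\gamma$ and $\nu_\delta$ are comparable. This proves (1).

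Suppose that $\gamma$ is not valuative and commutes with noncommuting $\delta_1,\delta_2$. Theorem~\ref{thm:pairs} gives valuations $\nu_i$ with $\gamma\in\D_{\nu_i}$ and nonzero elements of $\langle\gamma,\delta_i\rangle\cap\I_{\nu_i}$. These two elements do not commute, so $\nu_1,\nu_2$ are incomparable. This contradicts \eqref{eqn:incomp}.
\end{proof}

From now on $K$ and $L$ have dimensions $n,m\ge2$, and $\Psi$ is bijective on commuting pairs.

Call a valuation {\em visible} if its value group has no nonzero $\ell$-divisible convex subgroup, and its residue field is finitely generated and transcendental over some subfield. Let $\nu$ be a visible valuation of $K$. By \eqref{eqn:incomp}, applied to two discrete valuations, $\G_{\KK_\nu}$ is a nonzero group with trivial center. Thus $\D_\nu$ is noncommutative, it is the centralizer of $\I_\nu$, and its center is $\I_\nu$. By Lemma~\ref{lemm:local}, the valuation $\nu':=\nu_{\Psi(\I_\nu)}$ of $L$ is defined and satisfies
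$$
\Psi(\I_\nu)=\I_{\nu'},\qquad\Psi(\D_\nu)=\D_{\nu'}.
$$
We call $\nu'$ the {\em partner} of $\nu$. Taking partners respects refinement, and if $\nu'$ is visible then its partner is $\nu$. The induced isomorphism $\Psi_\nu:\G_{\KK_\nu}\ra\G_{\LL_{\nu'}}$ is bijective on commuting pairs.

\begin{lemm}
\label{lemm:force}
\
\begin{enumerate}
\item If $\D_\mu$ is nontrivial on $1-u$ and on $1-f/u$, then $\mu(f)\le0$.
\item Let $\gamma_1,\gamma_2\in\G_F$ be noncommuting valuative elements and $f$ a unit for both $\nu_{\gamma_i}$. Then $\gamma_1(1-u)\neq0$ and $\gamma_2(1-f/u)\neq0$, for some $u\in F$.
\item For each finite $T\subset L^*$ there is a finite set $H(T)\subset\hat K^*$ of classes with nonempty support on $X$, with the following property: if $\nu$ is visible and $\D_\nu$ is nontrivial on each $h\in H(T)$, then $T$ consists of $\nu'$-units.
\end{enumerate}
\end{lemm}

\begin{proof}
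(1) If $\mu(f)>0$ then $\mu(u)>0$ or $\mu(f/u)>0$.

(2) The valuations $\nu_{\gamma_i}$ are incomparable. On the residue field of their finest common coarsening they are independent, and the $\gamma_i$ are nonzero there. Choose $u$ by the approximation theorem, close to $1$ at the first and to $f$ at the second.

(3) Let $f\in T\cup T^{-1}$. Part (2), for two divisorial valuations of $L$, gives a $u$ such that $1-u$ and $1-f/u$ are nontrivial in $\hat L^*$. Choose two divisors $A_1,A_2\subset X$ on which the images of all these classes stay nontrivial. By (1), $T$ consists of units for their partners. Now apply (2) to the inertia generators of these partners. The images of the new classes ramify along $A_1$ or $A_2$, and they form $H(T)$.
\end{proof}

Write $\nu_0$ for the restriction of a valuation $\nu$ to the ground field, $r(\nu)$ for the rational rank of $\Gamma_\nu/\Gamma_{\nu_0}$, and $d(\nu)$ for the transcendence degree of the residue extension. On $K$ we have $r(\nu)+d(\nu)\le n$. In case of equality $\nu$ is an {\em Abhyankar} valuation; then so are its coarsenings, and $\Gamma_\nu/\Gamma_{\nu_0}$ and the residue extension are finitely generated.

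Let $\pi_\nu:\I_\nu\ra\I_{\nu_0}$ be the restriction, and call $\nu$ {\em pure} if $\pi_\nu$ is onto. With $Q=\Gamma_\nu/\Gamma_{\nu_0}$, the kernel and cokernel of $\pi_\nu$ are dual to $Q/\ell$ and $Q[\ell]$. Hence
\begin{equation}
\label{eqn:index}
\begin{array}{ll}
\dim\Ker(\pi_\nu)\le r(\nu)&\text{ if $\nu$ is pure},\\
\dim\Ker(\pi_\nu)=r(\nu)+\dim\Coker(\pi_\nu)&\text{ if $\nu$ is Abhyankar}.
\end{array}
\end{equation}
A {\em flag} is a composite of divisorial valuations, trivial on the ground field. A valuation of $K$ is {\em standard} if it is the composite of a valuation with $d=n$ and a flag on its residue field.

The next lemma is a version, over a valued base, of Pop's density theorem \cite{P1}. The proof of (1) follows Kuhlmann's method \cite{K1}.

\begin{lemm}
\label{lemm:approx}
Let $\nu$ be a valuation of $K$ of residue characteristic $\neq\ell$ and $V\subset K^*$ a finite set.
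\begin{enumerate}
\item There is an Abhyankar valuation $\mu$ extending $\nu_0$ such that every element of $\I_\nu$ agrees on $V\cup k^*$ with an element of $\I_\mu$.
\item If $\nu$ is Abhyankar, there is a standard valuation $\mu$ extending $\nu_0$, with embeddings of groups $\Gamma_\nu\subset\Gamma_\mu$ and of fields $\KK_\nu\subset\KK_\mu$, of finite index and degree prime to $\ell$, which respect the values and residues of elements of $V\cup k^*$.
\end{enumerate}
In particular, $\mu$ in {\rm (1)} can be taken standard.
\end{lemm}

\begin{proof}
Let $K_0=k(x_1,\ldots,x_r,z_1,\ldots,z_d)$, with $r=r(\nu)$ and $d=d(\nu)$, where the $\nu(x_i)$ are independent modulo $\Gamma_{\nu_0}$ and the $z_j$ have algebraically independent residues.

(1) Let $\Omega\subset\bar K$ be the fixed field of an $\ell$-Sylow subgroup of the absolute inertia group of $\nu$. It is a tame field, i.e., it is henselian and all its algebraic extensions are tame. Its value group is $\Gamma_\nu\otimes\Z_{(\ell)}$. Let $\Omega_0$ be the algebraic closure of $K_0$ in $\Omega$. We use two results from \cite[Lemma 3.7 and Theorem 1.4]{K2}. A relatively algebraically closed subfield of a tame field, with algebraic residue extension, is tame, has the same residue field, and the quotient of value groups is torsion-free. A tame field is existentially closed in every tame valued field extending it with the same value group and residue field. Thus $\Omega_0$ is existentially closed in $\Omega$, and has the same value group.

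Let $U$ be a smooth affine model of $K$ on which the elements of $V$ are units. We obtain a point $u\in U(\Omega_0)$ with $\nu(f(u))=\nu(f)$ for all $f\in V$. Let $\xi\in U$ be its image. The valuation induced on $k(\xi)\subset\Omega_0$ is Abhyankar, as it is on $K_0$. Regular parameters at $\xi$ define a flag with residue field $k(\xi)$; let $\mu$ be the composite. A character of $\Gamma_\nu$ extends to $\Gamma_\nu\otimes\Z_{(\ell)}$ and restricts to the value group of $k(\xi)$, which is a direct summand of $\Gamma_\mu$.

(2) Every ordering $o$ of $\Gamma_{\nu_0}\oplus\Z^r$ extending that of $\Gamma_{\nu_0}$ defines a monomial valuation $\nu_o$ of $K_0$. All these agree on $k(z_1,\ldots,z_d)$ and have the same residue field. The signs of $\nu$ on a finite subset of $K_0$ are determined by finitely many strict linear inequalities on the $\nu(x_i)$. Solve them in $\Gamma_{\nu_0}\otimes\Q$ (in $\Q$, if $\nu_0$ is trivial), and add lexicographically ordered infinitesimals. This gives a standard $\nu_o$ which is {\em close} to $\nu$, i.e., has the same signs on a prescribed finite set.

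Extend $\nu$ to a normal closure $M$ of $K/K_0$, and let $Z\subset{\rm Aut}(M/K_0)$ be its stabilizer. The space of valuations is compact in the topology given by signs, and extensions to $M$ are conjugate. So $\nu_o$ has an extension $\mu$ close to $\nu$. It is standard, its stabilizer $Z'$ lies in $Z$, and its conjugates under $Z$ are also close to $\nu$.

Let $N$ be $K$ or $M$. The value group and the residue field of $(N,\nu)$ have finite presentations over those of $K_0$. Each relation says that some element is a unit, or has positive value, and so it holds for $\mu$ too. This gives compatible embeddings into the value group and residue field of $(N,\mu)$. In particular, the product $ef$ of ramification index and residue degree of $N/K_0$ at $\nu$ divides that at $\mu$.

For a normal extension, $ef$ is the order of the stabilizer, up to powers of the residue characteristic (Ostrowski). Hence $[Z:Z']$ is prime to $\ell$. Conjugating $\mu$, we may assume that $Z'$ contains an $\ell$-Sylow subgroup of $Z\cap{\rm Aut}(M/K)$. Then the $\ell$-part of $ef$ is the same at $\nu$ and at $\mu$ for $M/K_0$ and for $M/K$, and therefore for $K/K_0$.
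\end{proof}

Let $s$ be a closed point on a smooth surface over a perfect field $\kappa$, with regular parameters $x,y$. An ordering $o$ of $\Z^2$ with positive basis vectors defines, by expansion in $\kappa(s)[[x,y]]$, a {\em monomial valuation} $\nu_o$ with value group $\Z^2$ and residue field $\kappa(s)$. Every flag of length two has this form on some model, with $o$ lexicographic.

\begin{lemm}
\label{lemm:monomial}
Let $\nu$ be the composite of a valuation of $K$ whose residue field is the field of such a surface, of $\nu_o$, and of any valuation $\rho$ of $\kappa(s)$. Then $\Psi(\I_\nu)$ consists of valuative elements.
\end{lemm}

\begin{proof}
On the surface, an inertia element sends a function with leading term $cx^ay^b$ to $\gamma_0(c)+a\alpha+b\beta$, with $\gamma_0\in\I_\rho$ and $\alpha,\beta\in\Z/\ell$. Finitely many functions keep their leading terms for all weights on $x,y$ in some nonempty open cone. If $(\alpha,\beta)\neq0$, this cone contains a primitive integral vector congruent to $(\alpha,\beta)$. It defines a divisorial valuation with residue field $\kappa(s)(z)$, which we compose with the Gauss extension of $\rho$.

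Thus the elements of $\I_\nu$ with $(\alpha,\beta)\ne0$ are limits of inertia elements with noncommutative centralizer. They generate $\I_\nu$, and we apply Lemma~\ref{lemm:local}.
\end{proof}

\begin{coro}
\label{coro:valuative}
If $\nu$ has residue characteristic $\neq\ell$, then $\Psi(\I_\nu)$ consists of valuative elements.
\end{coro}

\begin{proof}
By Lemmas~\ref{lemm:approx} and \ref{lemm:local}(3) we may assume that $\nu$ is standard. Refine it so that $d(\nu)=0$, and apply Lemma~\ref{lemm:monomial}.
\end{proof}

\begin{lemm}
\label{lemm:scalar}
An automorphism $\Psi$ of $\G_K$ with $\Psi(\D_\nu)\subset\D_\nu$ for all divisorial $\nu$ is a scalar.
\end{lemm}

\begin{proof}
Suppose that $g=\Psi^*(f)$ is not a power of $f$ in $\hat K^*$. Let $M$ be obtained from $K$ by adjoining an $\ell$-th root of $f$, and $\sqrt{-1}$ if $\ell=2$. By Kummer theory over $K(\mu_\ell)$, the element $g$ is not an $\ell$-th power in $M$. Lemma~\ref{lemm:split}(2) gives a divisorial $\nu$ such that $\D_\nu$ kills $f$ but not $g$, a contradiction. So every vector is an eigenvector of $\Psi^*$.
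\end{proof}

\section{Specialization: generalities}
\label{sect:spec}

In this section we assume (A) or (B), and find many valuations whose partners have finitely generated residue extensions. In case (A) put $T_k=T_l=\emptyset$.

\begin{lemm}
\label{lemm:curves}
Let $\nu$ be visible. Assume that $\KK_\nu$ and $\LL_{\nu'}$ are function fields of curves over perfect fields $\kappa,\kappa'$ of characteristic $\neq\ell$. If one of $\kappa,\kappa'$ is locally finite then so is the other, and $\Psi_\nu$ is bijective on inertia groups of closed points.
\end{lemm}

\begin{proof}
Say $\kappa$ is locally finite. Every nontrivial valuation of $\KK_\nu$ is a closed point, so a class is nonzero on only finitely many valuative elements. Let $f\in\LL_{\nu'}$ have a simple zero. If $\kappa'$ is not locally finite, it has infinitely many generic valuations. A Gauss extension of each, followed by a simple zero of the reduction of $f$, gives infinitely many valuative elements which are nonzero on $f$. This contradicts Corollary~\ref{coro:valuative}. The same corollary gives the bijection.
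\end{proof}

Let $T\supset T_k$ be a finite subset of $k^*$. Call a valuation $\rho$ of $k$ {\em $T$-maximal} if $T$ consists of $\rho$-units and $\I_\rho$ is maximal among inertia groups of such valuations. These exist by Zorn's lemma and Lemma~\ref{lemm:local}(1). Coarsening $\rho$, we may arrange that $\Gamma_\rho$ has no nonzero $\ell$-divisible convex subgroup. Refining it instead, we may arrange that its residue field $\bk_\rho$ is locally finite.

\begin{defn}
A {\em test valuation} is a visible, pure, Abhyankar valuation $\nu$ with $d(\nu)=1$, such that $\nu_0$ is $T$-maximal for some $T$ and has locally finite residue field of characteristic $\neq\ell$.
\end{defn}

Let $\rho$ be generic and $1\le d\le n$. Take a general linear section $S$ of dimension $d$ of $X_\rho$, over the algebraic closure of $\bk_\rho$. Its generic point maps to a regular point $\xi\in X_\rho$. Compose the Gauss extension of $\rho$ with the flag given by regular parameters at $\xi$. The result is a {\em section valuation} of dimension $d$ over $\rho$. It is pure and Abhyankar, and its residue field becomes the function field of $S$ after extension of constants. Finitely many given classes with nonempty support on $X$ stay ramified on $S$. Taking $d=1$ and using Lemma~\ref{lemm:force}(3), we get test valuations whose partners have residue characteristic $\neq\ell$.

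\begin{prop}
\label{prop:test}
We have $m=n$. Let $\nu$ be a test valuation whose partner $\nu'$ has residue characteristic $\neq\ell$. Then $\nu'$ is pure and Abhyankar, $\LL_{\nu'}$ is the function field of a curve over a locally finite field, and $\Psi_\nu$ is bijective on inertia groups of closed points. In case {\rm (B)}, $\I_{\nu'_0}=0$.
\end{prop}

\begin{proof}
Let $\nu_0$ be $T$-maximal and put $J=\I_{\nu_0}$. In case (B), $J=0$. In case (A) we identify $\G_k$ with $\G_l$, so that $J$ is also the image of $\I_{\nu'}$.

There is an $N\ge1$ with $\nu(a^N-1)>0$ for all $a\in T$. By Lemma~\ref{lemm:local}, these inequalities hold for every valuation whose inertia group meets a suitable neighborhood $U$ of some $\gamma\in\I_\nu$. For such valuations, $T$ consists of units.

Let $\rho$ be any refinement of $\nu'_0$. Apply Lemma~\ref{lemm:approx} to $\nu'$, refine the resulting standard valuation by a flag so that $d=0$, and then by an extension of $\rho$. We get an Abhyankar valuation $\lambda$ of $L$ extending $\rho$, with $r(\lambda)=m$, such that $\I_\lambda$ meets $\Psi(U)$ and its image contains $J$. By Lemma~\ref{lemm:monomial},
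$$
\Psi^{-1}(\I_\lambda)\subset\I_\mu
$$
for some valuation $\mu$ of $K$. Then $T$ consists of $\mu$-units and the image of $\I_\mu$ contains $J$. By maximality, $\I_{\mu_0}=J$ and $\mu$ is pure, so that $\dim\Ker(\pi_\mu)\le n$. In case (A), it follows that $\pi_\lambda$ has image $J$ and kernel of dimension $\le n$. In case (B), $\dim\I_\lambda\le n$. In both cases \eqref{eqn:index} gives
$$
m+\dim(\I_\rho/J)\le n.
$$
By symmetry $m=n$, and then $\I_\rho=J$. Thus every refinement of $\nu'$ is pure.

Refine $\nu$ by a closed point of its residue curve. By Corollary~\ref{coro:valuative}, $\Psi$ maps the new inertia group into that of a refinement $\nu''$ of $\nu'$, and $\dim\Ker(\pi_{\nu''})\ge n$. By \eqref{eqn:index}, $r(\nu'')=n$. Hence $\nu''$ and $\nu'$ are Abhyankar, and $r(\nu')=\dim\Ker(\pi_{\nu'})=n-1$. We conclude by Lemma~\ref{lemm:curves}.
\end{proof}

\begin{prop}
\label{prop:section}
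Let $T\subset k^*$ be a sufficiently large finite set and $\rho$ a $T$-maximal valuation without nonzero $\ell$-divisible convex subgroups. Let $\nu$ be a section valuation of dimension two over $\rho$. Then $\KK_\nu/\bk_\rho$ and $\LL_{\nu'}/\bl_{\nu'_0}$ are finitely generated of transcendence degree two, and $\bk_\rho$, $\bl_{\nu'_0}$ have generic rank zero. We may arrange that a given finite subset of $L^*$ consists of $\nu'$-units.
\end{prop}

\begin{proof}
The valuation $\nu$ is visible, and the last claim follows from Lemma~\ref{lemm:force}(3). By maximality, $\bk_\rho$ has generic rank zero, with respect to the image $\bar T$ of $T$.

Compose $\nu$ with a section valuation of dimension one of $\KK_\nu$, over a generic valuation with locally finite residue field. This is a test valuation $\mu$ to which Proposition~\ref{prop:test} applies. Its partner refines $\nu'$. Hence $\nu'$ is Abhyankar, and it is pure because $\I_{\nu'_0}\subset\I_{\mu'_0}=J$. By \eqref{eqn:index}, $r(\nu')=n-2$ and $d(\nu')=2$.

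In case (B) we arrange that $T_l$ consists of $\nu'$-units, and then $\bl_{\nu'_0}$ has generic rank zero. In case (A), purity of $\nu$ and $\nu'$ implies that $\Psi_\nu^*$ matches the images of $\bl_{\nu'_0}^*$ and $\bk_\rho^*$. Let $\tau$ be a generic valuation of $\bl_{\nu'_0}$, coarsened so as to have no nonzero $\ell$-divisible convex subgroup. A Gauss extension $\tilde\tau$ to $\LL_{\nu'}$ is visible. By Lemma~\ref{lemm:force}(3) for $\Psi_\nu^{-1}$, the set $\bar T$ consists of units for its partner, whose inertia group is therefore trivial on $\bk_\rho^*$. So $\I_{\tilde\tau}$ is trivial on $\bl_{\nu'_0}^*$, i.e., $\I_\tau=0$.
\end{proof}

\section{One-dimensional subfields}
\label{sect:1-dim}

Consider the following property of $\Psi$:
\begin{itemize}
\item[(P)] for every pencil $F\subset L$ there is a pencil $E\subset K$ such that $\Psi^*(\hat F^*)$ is finite modulo $\hat E^*$.
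\end{itemize}
If both $\Psi$ and $\Psi^{-1}$ satisfy (P) then, by Lemma~\ref{lemm:finite}, $F\leftrightarrow E$ is a bijection, and $\Psi^*(\hat F^*)$ and $\hat E^*$ are commensurable. In this section $n=m=2$, and we prove:

\begin{prop}[Existence of pencils]
\label{prop:pencils}
In case {\rm (B)}, $\Psi$ satisfies {\rm (P)}.
\end{prop}

\begin{prop}[From pencils to fields]
\label{prop:fields}
If $\Psi$ and $\Psi^{-1}$ satisfy {\rm (P)}, then $\epsilon$ and $\iota$ as in Theorem~\ref{thm:main} exist.
\end{prop}

Both proofs use a connectedness lemma. In this section a flag has length two, i.e., it is a divisorial valuation together with a closed point of its residue curve.

Assume that taking partners is a bijection between the divisorial valuations of $K/k$ and of $L/l$. For a monomial valuation $\nu_o$ put $\nu_o'=\nu_{\Psi(\I_{\nu_o})}$. Nonzero elements of $\I_{\nu_o}$ are limits of divisorial inertia elements, by the proof of Lemma~\ref{lemm:monomial}. So $\nu_o'$ is trivial on $l$, by Lemma~\ref{lemm:local}(3). In particular, we get a bijection between flags, and thus between the closed points of partner curves. Since $r(\nu'_o)=2$, the valuation $\nu_o'$ is nontrivial on every pencil $F\subset L$. Let $c_F(\nu_o)\in C_F$ be its center.

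\begin{lemm}
\label{lemm:connected}
Under this assumption, let $s$ be a closed point on a smooth model of $K$. If the partners of all divisorial valuations centered at $s$ are nontrivial on $F$, then $c_F$ is constant on the flags centered at $s$.
\end{lemm}

\begin{proof}
Given two such flags, blow up until they are supported on a connected divisor with strict normal crossings, made of the exceptional curves and of curves meeting these at the centers of the flags. By assumption, $c_F$ is constant on the flags along one exceptional curve. It remains to compare the two flags at a crossing point, i.e., the two lexicographic orderings $o$.

The function $o\mapsto c_F(\nu_o)$ is locally constant on the compact space of orderings. Indeed, let $f\in F$ vanish only at $c_F(\nu_o)$. Then $\nu_{\Psi(\gamma)}(f)>0$ for some $\gamma\in\I_{\nu_o}=\Hom(\Z^2,\Z/\ell)$. For nearby orderings the same linear form defines a nearby character, and Lemma~\ref{lemm:local}(3) applies.

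The slope maps the space of orderings continuously onto $[0,\infty]$. Its fibers are single points, except over positive rational numbers. There a fiber consists of two refinements of one divisorial valuation centered at $s$, and $c_F$ agrees on them. So $c_F$ descends to a locally constant function on an interval.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fields}]
\

\step{1: Points} Let $\nu$ be divisorial and trivial on a pencil $E$, and let $F$ correspond to $E$. Since $\KK_\nu/E$ is finite, $\D_\nu$ kills only finitely many elements of $\hat E^*$. So $\D_{\nu'}$ kills only finitely many elements of $\hat F^*$. The principal units of a nontrivial valuation of $F$ have infinite image in $\hat F^*$, by approximation. Hence $\nu'$ is trivial on $F$, and it is divisorial. By symmetry, divisorial valuations correspond bijectively, the $E$-vertical ones to the $F$-vertical ones.

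Apply Lemma~\ref{lemm:connected} on a smooth projective model with a morphism to $C_E$. Its fibers are connected, so $c_F$ of a flag depends only on its center on $C_E$. By symmetry, we get a bijection $\beta_F$ from the closed points of $C_F$ to those of $C_E$, compatible with the centers of all flags.

\step{2: Maps of curves} Let $F_1\neq F_2$ be pencils and $j:F_2\ra F_1$ an $l$-embedding. Its graph defines a divisorial valuation of $F_1F_2$. Extend it to $L$, with residue curve $B$, and let $A$ be the partner curve. By Step 1, Lemma~\ref{lemm:factor} applies to the maps $A\ra C_{E_i}$. It gives a $k$-embedding
$$
j'\,:\,E_2\ra E_1^{\perf}
$$
which induces the same map as $j$ on closed points, via the $\beta_{F_i}$. The separable degree is the maximal number of closed points in a fiber, by Lemma~\ref{lemm:split}(1). So it is the same for $j$ and $j'$.

\step{3: The projective line} On a smooth projective model of $L$, choose three smooth hypersurface sections of the same degree, with linearly independent equations $u_0,u_1,u_2$; over finite fields see \cite{Po}. They are geometrically integral, so $l(u_1/u_0)$ and $l(u_2/u_0)$ are distinct pencils. Let $F=l(t)$ be the first one, and $\beta=\beta_F$. Passing through the second, we can apply Step 2 also to embeddings $F\ra F$.

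Take $t\mapsto t^N$, with $N\ge2$ prime to both characteristics. We get a separable map of degree $N$ from a Frobenius twist of $C_E$ to $C_E$, totally ramified over $\beta(0)$ and $\beta(\infty)$. By the Hurwitz formula,
$$
2\mathsf g(C_E)-2+\deg\beta(0)+\deg\beta(\infty)\le0.
$$
So $C_E=\P^1_k$ and these two points are rational. Changing the coordinate $t$ and using symmetry, we see that $\beta$ maps $\P^1(l)$ onto $\P^1(k)$. Write $E=k(x)$, with $x$ chosen so that $\beta$ fixes $0,1,\infty$.

We claim that $\beta:l\ra k$ is an isomorphism of fields. This is clear if $|l|\le3$. By Step 2, $\beta$ conjugates each element of ${\rm PGL}_2(l)$ to a projective transformation composed with a power of Frobenius. For $|l|>3$ the group ${\rm PSL}_2(l)$ is perfect, and so it goes into ${\rm PGL}_2(k)$. Looking at fixed points, we see that translations go to translations and multiplications by squares to multiplications. Thus $\beta$ is additive and $\beta(a^2b)=\beta(a^2)\beta(b)$. Squares generate the perfect field $l$ additively, and the claim follows. We identify $l=k$.

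\step{4: Finite fields} Let $k=\F_q$, and identify $t$ with $x$. We show that $\beta$ fixes all closed points, by an argument in the spirit of \cite{U}. By Step 2, for each separable $r\in k(t)$ there is an $r^\dagger\in k(t)$ of the same degree whose fibers over $0,1,\infty$ are, as sets, the images of those of $r$ under $\beta$. For irreducible polynomials this gives $\deg\beta(b)\le\deg b$, and by symmetry $\beta$ preserves degrees.

Hence $\beta$, acting on divisors, induces an automorphism $\theta$ of the group $U=\{r\in k(t)^*\,|\,r(0)=1\}$. If $r\in U$ is nonconstant with only simple zeros and poles, then $r^\dagger=\theta(r)$, by comparison of degrees. So for such $r$ and every closed point $b\neq0$,
\begin{equation}
\label{eqn:ones}
r(b)=1\quad\Longrightarrow\quad\theta(r)(\beta(b))=1.
\end{equation}
This extends to all $r\in U$. Indeed, let $r(b)=1$ and $\dv(r)=\sum_{i=1}^s\pm b_i$. By Dirichlet's theorem for the ray class group modulo $(0)+b$, there are closed points $e_0,\ldots,e_s=e_0$ of large degree with $e_{i-1}\pm b_i\sim e_i$ in that group. This writes $r$ as a product of functions with simple zeros and poles, and with value $1$ at $0$ and at $b$.

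Assume that $\beta$ fixes the points of degree $<d$, and let $b$ be given by an irreducible polynomial $P$ of degree $d\ge2$. There are $c,\tau\in k^*$ and a polynomial $Q$ with
$$
Q(0)=1,\qquad\deg Q<d,\qquad(t-\tau)^2\mid Q+ctP.
$$
For $d\ge3$, take $c=\tau=1$ and solve for the coefficients of $t$ and $t^2$ in $Q$. For $d=2$, choose $\tau$ with $P'(\tau)\neq0$, put $c=1/(\tau^2P'(\tau))$, and solve for the coefficient of $t$. All zeros and poles of $r=1+ctP/Q$ have degree $<d$, so $\theta(r)=r$. By \eqref{eqn:ones}, $\beta(b)=b$.

\step{5: The embedding} For $f\in L\setminus l$, apply Step 2 to $t\mapsto f$ and let $f'\in K^{\perf}$ be the image of $x$. For corresponding flags, the values of $f$ and $f'$ are closed points of $\P^1$ related by $\beta$. If $f,g$ are algebraically independent then so are $f',g'$, as they belong to different pencils. For $a\in l$ put $a'=a$.

Let $k$ be infinite. Then $f'$ is determined by the flags at which it takes each value in $k$, so $(af+b)'=af'+b$ for $a,b\in k$. Let $f,g$ be independent. For every $(a,b)\in k^2$ there is a flag at which $(f,g)=(a,b)$. At the corresponding flag, $(f',g')=(a,b)$ and $h=(f+g)'-f'-g'$ vanishes. So the constant term of an irreducible equation for $h$ over $k[f',g']$ vanishes on $k^2$, and $h=0$. In the same way $(fg)'=f'g'$. For dependent $f,g$, these identities follow by adding, or multiplying by, a third function independent of them. Thus $\iota(f)=f'$ is a field embedding.

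Let $k=\F_q$. Let $f_0,\ldots,f_r$ be nonconstant generators of $L$ and $H={\rm Spec}\,k[f_0,\ldots,f_r]$. By Step 4, Lemma~\ref{lemm:frob} applies to $q$-power powers of the $f_i'$. It gives a homomorphism $f_i\mapsto(f'_i)^{q^{e_i}}$, which is injective since its image has dimension two. Composing with Frobenius, we arrange $e_0=0$. Suppose that $f_i$ is independent of $f_0$ and that $f_0+f_i$ is also in the list. Then $e_i$ does not depend on the list, since
$$
\big(f_0'+(f_i')^{q^a}\big)^{q^e}=f_0'+(f_i')^{q^b}
$$
forces $e=0$ and $a=b$. So all sufficiently large lists give the same embedding $\iota$, and $\iota(f)$ is a Frobenius power of $f'$ for every $f$.

In both cases every flag of $K$, and hence every divisorial valuation, restricts under $\iota$ to the corresponding one of $L$. This restriction is injective, so $\iota(L)^{\perf}=K^{\perf}$, by Lemma~\ref{lemm:split}(1). Lemma~\ref{lemm:scalar} gives $\epsilon$.
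\end{proof}

We turn to Proposition~\ref{prop:pencils}. Fix a pencil $F\subset L$ and $t\in F\setminus l$, and put $W=\Psi^*(\hat F^*)$. We treat two cases. The second will show that if one ground field is not locally finite then neither is the other, so the two cases are exhaustive.

\begin{proof}[Proof of Proposition~\ref{prop:pencils} for $k$ and $l$ locally finite]
Divisorial valuations are test valuations. So they correspond bijectively, and so do the closed points of partner curves. Choose six nonconstant functions $r_i,s_i\in l(t)$, $i=1,2,3$, with simple zeros and poles on $\P^1$ and pairwise disjoint divisors. Put $f_i=r_is_i$. Let $X$ be a smooth projective model of $K$ on which the supports of the $\Psi^*(f_i)$ form a divisor with strict normal crossings.

We claim that every closed point of $X$ satisfies the hypothesis of Lemma~\ref{lemm:connected}. A divisorial valuation centered at a point is obtained by a sequence of blowups of points. Its curve $A$ is a projective line over a finite extension $k'$ of $k$. Let $B$ be the partner curve, $\kappa$ its field of constants, and $J_B$ its Jacobian. We first show that
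\begin{equation}
\label{eqn:class}
J_B(\kappa)[\ell]=0.
\end{equation}
The divisor maps modulo $\ell$ on $A$ and on $B$ have isomorphic kernels and cokernels. Thus $\Pic(B)/\ell=\Z/\ell$, and $J_B(\kappa)$ is $\ell$-divisible. If \eqref{eqn:class} fails, its $\ell$-primary part is infinite, and $\kappa$ contains the $\Z_\ell$-extension of the prime field. Then all residue fields of $B$ have $\ell$-divisible multiplicative groups. By Theorem~\ref{thm:pairs}, every commuting pair for $B$ generates a cyclic group. The same holds for $A$, so $\G_{k'}=0$ and there are no nontrivial unramified classes on $A$, nor on $B$. This implies \eqref{eqn:class}.

Suppose that the valuation of $B$ is trivial on $F$. The classes $\Psi^*(f_i)|_A$ can ramify only where $A$ meets the rest of the total transform of our divisor, that is, in at most two points. On $B$ the $f_i$ have disjoint divisors, so one of them is unramified. By \eqref{eqn:class}, $f_i=cy^\ell$ in $\kappa(B)$, with $c\in\kappa^*$. Thus $B$ dominates the curve
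$$
Z\,:\quad cy^\ell=r_i(t)s_i(t).
$$
The divisor of $r_i$ on $Z$ is divisible by $\ell$, but $r_i$ is not an $\ell$-th power in $\bar\kappa(Z)$, by Kummer theory. So $J_Z$ has a point of order $\ell$ over a finite field $\kappa_0\subset\kappa$ over which $B\ra Z$ is defined. Since $J_Z$ is an isogeny factor of $J_B$, the order of $J_Z(\kappa_0)$ divides that of $J_B(\kappa_0)$. This contradicts \eqref{eqn:class} and proves the claim.

Now let $A\subset X$ be a curve along which $W$ ramifies. Its partner lies over a point $c(A)\in C_F$, with multiplicity prime to $\ell$. Only finitely many $A$ have a given $c(A)$, since the image of a uniformizer at that point ramifies along each of them. By Lemma~\ref{lemm:connected}, curves with different $c(A)$ are disjoint.

If there are finitely many such $A$, then (P) follows from Lemma~\ref{lemm:finite}. Otherwise, since $\Pic(X)\otimes\Q$ is finite-dimensional, some nonconstant $g\in K$ has its divisor supported on these curves. Almost all $A$ are disjoint from this divisor, so $g$ is constant on them. Again (P) follows from Lemma~\ref{lemm:finite}.
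\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pencils} for $k$ not locally finite]
\

\step{1: General curves} Let $T\subset L^*$ be a finite set containing $\ell$ and $T_l$. Let $C$ be a smooth curve on a smooth projective model of $K$, such that all classes in $H(T)$ restrict to ramified classes on $C$. A general hyperplane section will do. Let $\nu$ be its valuation. Then $T$ consists of $\nu'$-units.

Reduce the surface and $C$ modulo a generic valuation with locally finite residue field. The Gauss extension, followed by a component of the reduction of $C$, is a test valuation. Its inertia generator is arbitrarily close to that of $\nu$, and $T$ consists of units for its partner. Refine this partner by a closed point, as in Proposition~\ref{prop:test}. With Lemma~\ref{lemm:local}(3) we obtain:
\begin{itemize}
\item[$(*)$] Let $g\in\mm_{\nu'}$, and let $f_1,f_2\in L^*$ be such that the $\Psi^*(f_i)|_C$ are defined and ramify at a common point. Then $L$ has a valuation $\lambda$ such that $T\cap l$ consists of units, $\lambda(g)>0$, and $\lambda(f_i)\notin\ell\Gamma_\lambda$.
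\end{itemize}
This has two consequences.

(a) {\em If $f$ is a $\nu'$-unit whose residue is algebraic over $\bl_{\nu'_0}$, then $\Psi^*(f)|_C$ is unramified.} Indeed, $g=1+a_1f+\cdots+a_ef^e\in\mm_{\nu'}$ for suitable $a_i\in l$. If the class were ramified, $(*)$ would give a $\lambda$ with $\lambda(f)\notin\ell\Gamma_\lambda$. Since $\Gamma_{\lambda_0}$ is $\ell$-divisible, $\lambda(f)$ has infinite order modulo $\Gamma_{\lambda_0}$. The terms of $g$ then have distinct values, and $\lambda(g)\le0$, a contradiction.

By (a), $d(\nu')\ge1$. Also $r(\nu')\ge1$, as $\I_{\nu'}\neq0=\I_{\nu'_0}$. So $\nu'$ is Abhyankar, and $\LL_{\nu'}$ is the function field of a curve $D$. By Lemma~\ref{lemm:curves}, its field of constants is not locally finite. In particular $l$ is not, and the situation is symmetric.

(b) {\em If $f_1,f_2\in F^*$ have disjoint divisors on $C_F$, and $\Psi^*(f_1)$ ramifies along a curve $A$, then $\Psi^*(f_2)$ restricts to an unramified class on the normalization of $A$.} Otherwise, on a model where the two supports have strict normal crossings, they meet. Both classes then ramify along a component through a common point, or along the exceptional curve of its blowup. So they ramify at a common point of a general hyperplane section. On the other hand, by compactness of the space of valuations, for large $T$ one of $f_1,f_2$ is a unit whenever $T\cap l$ consists of units. This contradicts $(*)$.

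\step{2: Bounded degree} Fix a smooth projective model $X$, and let $\mathsf g$ be the genus of its smooth hyperplane sections. For $a\in l$ put $h_a=\Psi^*(t-a)$, and let $r_a$ be the degree of $\supp_X(h_a)$. Fix distinct $a_1,\ldots,a_5\in l$. We claim that for all $a$,
\begin{equation}
\label{eqn:bound}
r_a\le8\mathsf g+4\sum r_{a_i}.
\end{equation}
Assume $r_a>0$, and let $T$ contain $t$, $t-a$, all $t-a_i$ and all $a_i-a_j$, $i\ne j$. Take a general pencil of hyperplane sections, given by a function $x_2$. By Lemma~\ref{lemm:split}(1), it has a fiber $C$ over a closed point $\{P(x_2)=0\}$, as in Step 1 and transversal to the supports of $h_a$ and the $h_{a_i}$, such that the $r_a$ points of $\supp_X(h_a)$ on $C$ are rational over its field of constants. Separating elements generate $k(C)^*$. So we can choose a $\nu$-unit $x_1$ which is separating on $C$ and whose class corresponds to a ramified class on $D$.

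We now specialize $D$, rather than $C$. Lemma~\ref{lemm:approx}(2) replaces $\nu'$ by a standard valuation, given by a curve $\tilde D$ on a residual surface, with $\tilde D\ra D$ of degree prime to $\ell$. Reduce this surface and $\tilde D$ modulo a generic valuation with locally finite residue field. Choose it so that, on the reduction $\bar D$, the zeros of all $t-a_i$ and the $\ell$-torsion points of the Jacobian are rational over the field of constants. As in Step 1, we get a test valuation $\mu'$ of $L$, with residue curve $\bar D$. Let $\mu$ be its partner on $K$.

We may assume that $\mu$ and $\nu$ have the same signs on any given finite set. For elements of $\mm_\nu$ this is Lemma~\ref{lemm:local}(3), since the inertia generators are close. Let $f$ be a $\nu$-unit. Lemma~\ref{lemm:force}(2), applied on $C$, gives a unit $u$ such that $1-u$ and $1-f/u$ restrict to ramified classes. By (a), the corresponding classes on $D$ are not classes of constants. This stays true on $\tilde D$, by taking norms, and on $\bar D$. Hence $\mu(f)\le0$, and likewise $\mu(1/f)\le0$.

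In particular $\mu(\ell)=0$, and Proposition~\ref{prop:test} applies to $\mu'$. So $\KK_\mu$ is the field of a curve $\bar C$ over a locally finite field, and its closed points correspond to those of $\bar D$.

We check that $\bar C$ is a good reduction of $C$. The group $\Gamma_{\mu_0}$ is $\ell$-divisible and $\I_\mu$ is nontrivial on $P(x_2)$. So the residue field $\kappa$ of $k(x_2)$ is algebraic over $\bk_{\mu_0}$. The residue $\bar x_1$ has a ramified class, so it is transcendental, and $k(x_1,x_2)$ has residue field $\kappa(\bar x_1)$. The extension $K/k(x_1,x_2)$ is unramified at $\nu$. It is therefore generated by a root $y$ of a monic $\nu$-integral polynomial $Q$ with $Q'(y)$ a unit. By the agreement of signs this also holds at $\mu$, and $\KK_\mu=\kappa(\bar x_1,\bar y)$. Finally, take an affine model of $C$ with good reduction over a finitely generated ring of constants, with $x_1$, $y$ and representatives of $h_a,h_{a_i}$ among its coordinates. Lift the generators of its coordinate ring to $\mo_\nu$, and the constants to $k[x_2]$. By the agreement of signs, the lifts lie in $\mo_\mu$ and the finitely many relations lie in $\mm_\mu$. Thus $\KK_\mu$ is the function field of a fiber of this model over $\kappa$.

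Hence $\bar C$ has genus $\mathsf g$, the class $h_a$ ramifies at $r_a$ closed points of $\bar C$, and $h_{a_i}$ at no more than $r_{a_i}$. The unramified classes form a space of dimension at most $2\mathsf g+1$ on $\bar C$, and at least $2\mathsf g(\bar D)$ on $\bar D$. So $\mathsf g(\bar D)\le\mathsf g$. The zeros of the $t-a_i$ on $\bar D$ are rational, so Lemma~\ref{lemm:hurwitz} bounds the separable degree $N$ of $t$ on $\bar D$ by $4\mathsf g+2\sum r_{a_i}$. Since $t-a$ has at most $2N$ zeros and poles, \eqref{eqn:bound} follows.

\step{3: The pencil} Let $\cS$ be the set of geometric components of the $\supp_X(h_a)$, $a\in l$. It is infinite. Otherwise, by Lemma~\ref{lemm:finite}, a subgroup of finite index in the span of the $h_a$ would lie in $\hat k^*$. By (a) for $\Psi^{-1}$, classes in $\hat k^*$ correspond to classes with empty support on a model of $L$, whereas the $t-a$ ramify along infinitely many divisors.

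Let $f\in F^*$. Almost all $A\in\cS$ lie in the support of some $h_a/h_b$ such that $(t-a)/(t-b)$ and $f$ have disjoint divisors. By (b) and \eqref{eqn:bound}, Lemma~\ref{lemm:family} applies to $W$ and $\cS$.
\end{proof}

\section{Proof}
\label{sect:proof}

We can now prove Theorem~\ref{thm:main} and its corollaries. By Proposition~\ref{prop:test}, $m=n$.

\step{1} For $n=2$ in case (B), the existence of $\epsilon$ and $\iota$ follows from Propositions~\ref{prop:pencils} and \ref{prop:fields}.

\step{2} We prove (P) in general. Let $F\subset L$ be a pencil, $W=\Psi^*(\hat F^*)$, and $\cS$ the set of geometric components of supports of elements of $W$ on $X$. Fix $t\in F\setminus l$ and a separable polynomial $P$ of degree five over $l$. Let $r$ be the degree of $\supp_X(\Psi^*(P(t)))$. Let $A\in\cS$ and $f_1,f_2\in F^*$, with $\Psi^*(f_1)$ ramified and $\Psi^*(f_2)$ unramified along $A$. We claim that
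\begin{equation}
\label{eqn:final}
\deg A\le4(\deg X)^2+2r\qquad\text{and}\qquad\Psi^*(f_2)|_A=1.
\end{equation}

Choose $\nu$ as in Proposition~\ref{prop:section}, with surface $S$. By good reduction and Bertini's theorem we may assume the following. The divisor $A$ cuts out an integral curve $\bar A\subset S$ of the same degree. The class $\Psi^*(f_1)$ ramifies along $\bar A$, and $\Psi^*(f_2)$ is trivial on $\bar A$ only if it is trivial on $A$. The support of $\Psi^*(P(t))$ on $S$ has degree $r$. We may also assume that $t,P(t),f_1,f_2$ are $\nu'$-units, that $P$ has a separable reduction $\bar P$ of degree five, and that the residues $\bar f_i$ are algebraic over $\bl_{\nu'_0}(\bar t\,)$.

Generic rank zero passes to finite extensions, so Step 1 applies to $\Psi_\nu$. It identifies $\bar t,\bar f_1,\bar f_2$ with functions on $S$, up to Frobenius, in such a way that $\bar f_i$ and $\bar P(\bar t\,)$ represent the restrictions of $\Psi^*(f_i)$ and $\Psi^*(P(t))$, up to a nonzero scalar. Hence $\bar A$ is a component, of multiplicity prime to $\ell$, of a fiber of the pencil containing $\bar t,\bar f_1,\bar f_2$. It follows that the class of $\bar f_2$ is trivial on $\bar A$. A general hyperplane section of $S$ has genus at most $(\deg X)^2$, and it meets $\bar A$ in $\deg A$ points of one fiber of $\bar t$. Lemma~\ref{lemm:hurwitz} completes the proof of \eqref{eqn:final}.

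Now (P) follows from Lemma~\ref{lemm:family}, or from Lemma~\ref{lemm:finite} if $\cS$ is finite. By Proposition~\ref{prop:fields}, this proves existence for $n=2$.

\step{3} We prove uniqueness. Let $\sigma$ be an automorphism of $K^{\perf}$ acting on $\G_K$ by a scalar. It fixes all divisorial valuations. So for nonconstant $f$ and every polynomial $Q$ over the prime field, $Q(f)$ and $Q(\sigma f)$ vanish along the same divisors. In characteristic zero, $f-\sigma f$ vanishes along infinitely many divisors, and $\sigma f=f$. In characteristic $p$, Lemma~\ref{lemm:finite} shows that $(f,\sigma f)$ maps onto a plane curve. This curve has infinitely many points over $\bar\F_p$, so it is defined over $\bar\F_p$, and almost all of these points have coordinates conjugate over $\F_p$. By Lemma~\ref{lemm:frob}, $\sigma f=f^{p^e}$ with $e\in\Z$. Comparing $f$, $g$ and $fg$ for independent $f,g$, we see that $e$ does not depend on $f$.

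\step{4} Let $n\ge3$. By Step 2 for $\Psi$ and $\Psi^{-1}$, the group $W$ is commensurable with $\hat E^*$, for a pencil $E$. So $\cS$ contains infinitely many geometric fibers of $E$. By \eqref{eqn:final}, each $h\in W$ is trivial on infinitely many fibers, and hence on the geometric generic fiber. Lemma~\ref{lemm:finite} and symmetry give
$$
\Psi^*(\hat F^*)=\hat E^*.
$$
This is condition (A) for the function fields $K/E$ and $L/F$, of dimension $n-1$. By induction, a scalar multiple of $\Psi$ is induced by an isomorphism $\iota$ with $\iota(F^{\perf})=E^{\perf}$. By Step 3, $\iota$ does not depend on $F$, up to Frobenius. Intersecting two pencils, we get $\iota(l)=k$. This proves Theorem~\ref{thm:main}.

\step{5} Corollary~\ref{coro:witt} follows from Lemma~\ref{lemm:milnor}. For Witt rings, recall that the fundamental ideal $I$ satisfies $I/I^2={\rm K}_1/2$ and $I^2/I^3={\rm K}_2/2$.

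\step{6} We prove Corollary~\ref{coro:adic}. The groups $K^*$ and $K^*/(1+\mm_\nu)$ have $\ell$-divisible torsion subgroups, and $\Gamma_\nu$ is torsion-free. So their characters modulo $\ell$ lift to $\Z_\ell$. By Theorem~\ref{thm:pairs}, commuting pairs lift as well, and Theorem~\ref{thm:main} applies to the reduction of $\Psi$. After identifying $L^{\perf}=K^{\perf}$ and rescaling, we may assume that $\Psi$ is the identity modulo $\ell$.

Let $\nu$ be divisorial and $\gamma$ the image under $\Psi$ of a generator of its $\ell$-adic inertia group. By Lemma~\ref{lemm:local} with coefficients $\Z_\ell$, the element $\gamma$ is valuative and $\Psi(\D_\nu)\subset\D_{\nu_\gamma}$. Reducing modulo $\ell$, we see that $\nu_\gamma$ refines $\nu$, so that $\Psi(\D_\nu)\subset\D_\nu$. The proof of Lemma~\ref{lemm:scalar}, with $\ell^e$-th roots, shows that $\Psi^*$ preserves every cyclic subgroup of the free $\Z/\ell^e$-module $K^*/(K^*)^{\ell^e}$. Thus $\Psi$ is a scalar modulo $\ell^e$ for all $e$, and so it is a scalar.

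\end{document}
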